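\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[letterpaper,textwidth=5.9in,top=1.1in,bottom=1.1in,centering]{geometry}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thrm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\vk}{\varkappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\Lin}{\mathcal L_{\mathrm{in}}}
\newcommand{\Lout}{\mathcal L_{\mathrm{out}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\title[The long wave limit for all time]{Exact decoupling of the good Boussinesq equation and the long wave limit for all time}
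\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Long waves of the good Boussinesq equation on the line are known to split into two Korteweg--de Vries waves on bounded, or logarithmically long, intervals of the KdV time. We prove that the splitting is exact. An analytic change of variables near zero conjugates the equation to two uncoupled isospectral flows of the Schr\"odinger operator, each a resummation of the KdV hierarchy. With these flows in place of KdV, the long wave limit holds uniformly for all $t\in\R$, in $H^s$ for every $s\geq-\frac12$, for profiles of any size whose low frequencies are integrable. For smooth profiles the error is $O(\ep^2)$ for all time.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns real solutions of the good Boussinesq equation on the line,
\[
u_{tt}-\tfrac43u_{xx}+\tfrac13u_{xxxx}+\tfrac43(u^2)_{xx}=0,
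\]
normalized as in \cite{HG}. Write $(u,u_t)=(q,r_x)$ and
\[
\Lambda_\ep:=\sqrt{\tfrac43-\tfrac13\ep^2\p_x^2},\qquad \Lambda:=\Lambda_1,\qquad v^\pm:=\tfrac12(q\mp\Lambda^{-1}r).
\]
A long wave is a solution of the form $v^\pm(t,x)=\ep^2v^{\ep,\pm}(\ep^3t,\ep x)$. The pair $v^\ep=(v^{\ep,+},v^{\ep,-})$ then satisfies
\begin{equation}\label{gB}\tag{gB$^\ep$}
v^{\ep,\pm}_t=\mp\p_x\Bigl[\tfrac1{\ep^2}\Lambda_\ep v^{\ep,\pm}-\tfrac23\Lambda_\ep^{-1}(u^\ep)^2\Bigr],\qquad u^\ep=v^{\ep,+}+v^{\ep,-}.
\end{equation}
Expanding in $\ep$ and discarding the coupling leads to two KdV equations,
\begin{equation}\label{KdV}
w^\pm_t=\mp\p_x\Bigl[\tfrac2{\sqrt3\ep^2}w^\pm-\tfrac1{4\sqrt3}w^\pm_{xx}-\tfrac1{\sqrt3}(w^\pm)^2\Bigr].
\end{equation}

Approximations of this kind were justified for smooth data in \cite{Schneider,WW}, and for \eqref{gB} at regularity just above $L^2$ in \cite{HY}. Harrop-Griffiths \cite{HG} recently proved convergence in $H^s$ for data in $H^s$, for every $s\geq-\frac12$. This is the whole range in which the equation is well-posed \cite{Kishimoto}. These results hold on a fixed interval $|t|\leq T$. Hong and Jang \cite{HJ} reached $|t|\leq c\log\frac1\ep$, with an error that grows exponentially in $t$. For related models, descriptions valid for all time are available near solitary waves; see, e.g., \cite{HW}.

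We ask whether general long waves remain a superposition of two independent waves forever. The equations \eqref{KdV} cannot describe such waves, since their dispersion relation is wrong at order $\ep^2\xi^5$. Kodama's normal form \cite{Kodama,GPR} suggests correcting \eqref{KdV} by the higher flows of the KdV hierarchy. This is an asymptotic procedure, and the higher order approximations it produces have been justified only on times too short for the corrections to have a macroscopic effect; see \cite[Section 4.2]{BCM}.

We will use all the flows of the hierarchy at once. Let $g(x;\vk,V)$ be the diagonal Green's function of $-\p_x^2+V+\vk^2$, and let $g^{[\geq2]}$ be its part of degree at least two in $V$. Our limiting equations are
\begin{equation}\label{full}\tag{KdV$^{\ep}_\infty$}
w^{\ep,\pm}_t=\mp\p_x\Bigl[\tfrac1{\ep^2}\Lambda_\ep w^{\ep,\pm}-F_\ep(w^{\ep,\pm})\Bigr],
\end{equation}
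where
\[
F_\ep(w):=\frac{4\sqrt3}{\pi\ep}\int_{1/\ep}^\infty\vk^2\sqrt{\vk^2-\ep^{-2}}\;g^{[\geq2]}\bigl(\vk,-\tfrac43w\bigr)\,d\vk .
\]
The two equations are not coupled. Each is a superposition of translation and the commuting flows of Killip and Vi\c san \cite{KV}, and each preserves the perturbation determinant of the KdV Lax operator $-\p_x^2-\frac43w$. Formally, they read
\[
w_t=\mp\tfrac2{\sqrt3\ep^2}\sqrt{1+\ep^2\mathcal R}\;w_x,\qquad \mathcal R=-\tfrac14\p_x^2-\tfrac43w-\tfrac23w_x\p_x^{-1},
\]
where $\mathcal R$ is the Lenard recursion operator. The first two terms of the binomial series give \eqref{KdV}. By a solution of \eqref{full} we mean a distributional solution that is a limit of $H^\infty$ solutions in $H^{-\frac12}$, locally uniformly in time.

To state our first result, let $Y:=L^1+\p_xL^2$, with norm $\inf\{\|a\|_{L^2}+\|b\|_{L^1}:f=a_x+b\}$. For $f\in H^{-\frac12}$, membership in $Y$ is a condition on low frequencies only; it holds whenever $P_{\leq1}f\in L^1$. We also need the Fourier multiplier
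\[
M_\ep:=e^{\frac{\ep}{2\sqrt3}\p_x}\bigl(1+\tfrac\ep3\Lambda_\ep^{-1}\p_x\bigr)^{-1}.
\]
Its symbol has modulus $\simeq1$ and equals $1+O(\ep^2\xi^2)$.

\begin{thrm}[The long wave limit for all time]\label{t:main}
Let $s\geq-\frac12$ and $R>0$. Set $\nu:=\ep$ if $s>-\frac12$, and $\nu:=\ep\sqrt{\log(1/\ep)}$ if $s=-\frac12$. There is $\ep_0>0$ such that the following hold for $0<\ep\leq\ep_0$, with constants depending only on $s$ and $R$.
\begin{enumerate}[(i)]
\item Let $v^\ep$ solve \eqref{gB} with $\|v^\ep(0)\|_{H^s\cap Y}\leq R$. Then $\sup_{t\in\R}\|v^\ep(t)\|_{H^s}\lesssim1$, and there are solutions $w^{\ep,\pm}\in C(\R;H^s)$ of \eqref{full} such that
\begin{equation}\label{rate1}
\sup_{t\in\R}\|M_\ep v^{\ep,\pm}(t)-w^{\ep,\pm}(t)\|_{H^s}\lesssim\nu .
\end{equation}
If $s>0$, then also
\begin{equation}\label{rate2}
\sup_{t\in\R}\|v^{\ep,\pm}(t)-w^{\ep,\pm}(t)\|_{H^{s-2}}\lesssim\ep^2 .
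\end{equation}
If the initial data converge in $H^s$ as $\ep\to0$, then
\begin{equation}\label{limit}
\lim_{\ep\to0}\,\sup_{t\in\R}\|u^\ep(t)-w^{\ep,+}(t)-w^{\ep,-}(t)\|_{H^s}=0 .
\end{equation}
\item Conversely, given data with $\|w^{\ep,\pm}(0)\|_{H^s\cap Y}\leq R$, there are global solutions of \eqref{full} with these data, and a global solution of \eqref{gB}, for which the same conclusions hold.
\end{enumerate}
\end{thrm}

The identity \eqref{limit} is the analogue of \cite[Theorem 1.1]{HG} with $T=\infty$. It covers the same range of $s$ and also loses no derivatives. The profiles may be large, they may contain infinitely many solitons, and no genericity is assumed. We do pay for $T=\infty$ with the hypothesis that the data lie in $Y$. Its role is to bound the total phase shift that one wave can cause in another. We make no claim for data outside $Y$.

The error in Theorem~\ref{t:main} does not accumulate because the two systems are exactly equivalent. Let $\p_x^{-1}:=\int_{-\infty}^x$, understood as an improper integral, and let $X$ be the Banach space of $f\in H^{-\frac12}$ for which $\p_x^{-1}P_{\leq1}f$ exists and
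\[
\|f\|_X:=\|f\|_{H^{-\frac12}}+\|\p_x^{-1}P_{\leq1}f\|_{L^\infty}<\infty .
\]
Note that $H^{-\frac12}\cap Y\subseteq X$.

\begin{thrm}[Exact decoupling]\label{t:exact}
Take $\ep=1$. There are a ball $\cB\subseteq X\times X$ centered at zero and a real-analytic diffeomorphism $\cW$ from $\cB$ onto a neighborhood of zero in $X\times X$ with the following properties.
\begin{enumerate}[(i)]
\item The map $\cW$ commutes with translations, $\cW(0)=0$, and $d\cW(0)=M_1$. For each $s\geq-\frac12$, we have $v\in H^s$ if and only if $\cW(v)\in H^s$.
\item If $v$ solves \eqref{gB} and takes values in $\cB$, then $\cW(v)$ solves \eqref{full}. Every $H^\infty$ solution of \eqref{full} with values in $\cW(\cB)$ arises in this way.
\item If $v(0)$ is sufficiently small in $H^{-\frac12}\cap Y$, then $v(t)\in\cB$ for all $t\in\R$.
\end{enumerate}
\end{thrm}

Thus the good Boussinesq equation has a normal form of Kodama's type with no remainder. The solutions in Theorem~\ref{t:main} are obtained by applying a rescaling of $\cW$ to $v^\ep$. In particular, $w^\ep(0)$ is close to $v^\ep(0)$ but not equal to it. Such a correction is to be expected, since the speeds of solitons must match exactly.

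We now describe the proof. The equation has the Lax pair (see \cite{HG})
\begin{equation}\label{Lax}
L=\p_x^3-\p_x+q\p_x+\p_xq+r,\qquad P=\p_x^2+\tfrac43q,\qquad L_t=[P,L].
\end{equation}
The cubic $k^3-k$ has two critical points, one for each direction of propagation. Near either of them, two of the three solutions of $L\psi=\lambda\psi$ satisfy a second order equation whose coefficients are holomorphic in $\lambda$. We turn this into a Schr\"odinger equation, with a potential independent of $\lambda$, by a holomorphic gauge transformation. Finding the transformation is a Wiener--Hopf problem on a contour that stays away from the spectrum. The problem has small norm, and it never sees the individual eigenvalues or the reflection coefficient. This is why the estimates are uniform in time and survive in $H^{-\frac12}$.

Several ingredients have a history. The reduction of $L$ to a second order equation with an energy-dependent potential goes back to McKean \cite{McKean}; see also \cite{BK}. Deducing differential equations from uniqueness in a factorization problem is the dressing method \cite{ZS,SW}, and we normalize Jost solutions as in \cite{BC}. The closest precedent we know for Theorem~\ref{t:exact} is algebraic: Givental \cite{Givental} constructed formal tau functions of the Gelfand--Dickey hierarchies from products of KdV tau functions. We are not aware of an earlier conjugacy on a space of functions.

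Section~\ref{s:Jost} constructs the Jost solutions of $L$. Section~\ref{s:map} constructs $\cW$ and proves parts (i) and (ii) of Theorem~\ref{t:exact}. Section~\ref{s:AP} gives bounds for \eqref{full} that are uniform in $t$ and $\ep$. Section~\ref{s:LW} proves Theorem~\ref{t:main} and Theorem~\ref{t:exact}(iii).

\section{Jost solutions}\label{s:Jost}

We first fix notation. For $K>0$ let $\|f\|_{H^s_K}^2:=\int(K^2+\xi^2)^s|\hat f|^2\,d\xi$. A norm without a subscript is the $H^{-\frac12}$ norm, so that
\begin{equation}\label{Kint}
\int_1^\infty\|f\|_{H^{-1}_K}^2\,dK\simeq\|f\|^2 .
\end{equation}
We use the same symbols for spaces of functions and of pairs, and we identify $v=(v^+,v^-)$ with $(q,r)=(v^++v^-,\Lambda(v^--v^+))$. The operator $P_{\leq N}$ has symbol $\chi(\xi/N)$, where $\chi$ is smooth, even, equal to $1$ on $[-1,1]$, and supported in $(-2,2)$. We write $f_{\leq N}=P_{\leq N}f$ and $f_{>N}=f-f_{\leq N}$. For a holomorphic map $G$, the term of degree $\ell$ in its Taylor series at zero is $G^{[\ell]}$, and $G^{[\geq2]}:=\sum_{\ell\geq2}G^{[\ell]}$. In fixed-time statements in Sections~\ref{s:Jost} and~\ref{s:map}, functions may be complex-valued.

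From \cite[Theorems 1.2 and 1.6]{HG} (see also \cite{CS}) we take the following. If $\ep=1$ and $\|v(0)\|$ is small, then \eqref{gB} has a global solution with $\|v(t)\|\simeq\|v(0)\|$. This solution is jointly continuous in $(t,v(0))$ in each $H^s$ with $s\geq-\frac12$, and smooth solutions are unique.

The space $X^\infty:=X\cap H^\infty$ is dense in $X$. Since $\p_xH^{\frac12}\subseteq X$, the map $y\mapsto v(\cdot+y)$ is smooth into $X$ when $v\in X^\infty$. For the same reason, a solution with data in $X^\infty$ stays in $X^\infty$, and $(t,y)\mapsto v(t,\cdot+y)$ is smooth into $X$. Hence any quantity that is holomorphic in $v\in X$ and commutes with translations is smooth in $(t,x)$ along such a solution. We use this without further comment.

Our spectral parameter is $\vk$. Using the principal square root, we set
\[
\zeta:=\vk^2,\qquad\gamma:=\sqrt{(1-\zeta)/3},\qquad\Omega:=\{\vk:\Re\zeta<\tfrac12\},\qquad\Gamma:=\p\Omega .
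\]
The numbers $\gamma+\vk$, $\gamma-\vk$, $-2\gamma$ are the three roots of $k^3-k=\lambda$, where $\lambda:=2\gamma-8\gamma^3$. If $\vk=\sin\phi$, then $\sqrt3\gamma=\cos\phi$, the set $\Omega$ corresponds to $|\Re\phi|<\frac\pi4$, and
\[
\Re\vk=\sin(\Re\phi)\cosh(\Im\phi),\qquad\Re(3\gamma\pm\vk)=2\sin\bigl(\tfrac\pi3\pm\Re\phi\bigr)\cosh(\Im\phi).
\]
Thus, if $\Gamma^*$ is a neighborhood of $\Gamma$ of small fixed width,
\begin{equation}\label{gaps}
|\Re\vk|\simeq\langle\vk\rangle\quad\text{on }\Gamma^*,\qquad\Re(3\gamma\pm\vk)\simeq\langle\vk\rangle\quad\text{on }\Omega\cup\Gamma^*.
\end{equation}

A function with logarithmic derivative $k+\mu$ solves $L\psi=(k^3-k)\psi$ exactly when
\begin{equation}\label{Ric}
\pi_k(\p_x)\mu=-(2k+\p_x)q-r-Q,\qquad Q:=(3k+\tfrac32\p_x)\mu^2+\mu^3+2q\mu,
\end{equation}
where $\pi_k(z):=z^2+3kz+3k^2-1$. The zeros of $\pi_k$ are the other two roots of the cubic minus $k$. We call $k$ \emph{admissible} if both zeros satisfy $|\Re z|>c_0\langle k\rangle$, for a small fixed $c_0>0$. By \eqref{gaps}, the numbers $\gamma\pm\vk$ are admissible for $\vk\in\Gamma^*$, and $\pm2\gamma$ are admissible for $\vk\in\Omega\cup\Gamma^*$.

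\begin{lem}\label{l:Ric}
Let $\|v\|$ be small and $k$ be admissible. Put $K:=\langle k\rangle$ and $n_K:=\|v\|_{H^{-1}_K}+K^{-1}\|v\|$. Then \eqref{Ric} has a unique small solution $\mu\in H^{\frac12}_K$. It is holomorphic in $(k,v)$ and satisfies $\|\mu\|_{H^{1/2}_K}\lesssim\|v\|$. Moreover,
\begin{equation}\label{split}
\mu=-\frac{2kq_{\leq1}+r_{\leq1}}{3k^2-1}+\mathfrak a_x+\mu^{[\geq2]},
\end{equation}
where $\mathfrak a$ is linear in $v$, and with $\mathfrak c:=\p_x^{-1}q_{>1}+\p_x^{-2}r_{>1}$ we have
\[
\|\mu\|_{L^2}+\|\mathfrak a\|_{H^1}+K^{-1}\|\mu+\mathfrak c\|_{H^1}\lesssim n_K,\qquad\|\mu^{[\geq2]}\|_{L^1}\lesssim K^{-2}\|v\|^2 .
\]
\end{lem}

\begin{proof}
Admissibility gives $|\pi_k(i\xi)|\simeq K^2+\xi^2$. It also shows that the kernel of $\pi_k(\p_x)^{-1}$ and its derivative have $L^1$ norms $O(K^{-2})$ and $O(K^{-1})$. Set
\[
[h]:=\min\bigl\{K^{-\frac12}\|h\|_{H^1_K},\ \|h\|_{L^\infty}+K^{-1}\|h_x\|_{L^\infty}\bigr\}.
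\]
Multiplication by $h$ has norm $O([h])$ on $L^2$ and on $H^1_K$, and hence on $H^{\frac12}_K$. Also $\|\mu\|_{L^p}\lesssim K^{-1/p}\|\mu\|_{H^{1/2}_K}$ for $2\leq p\leq4$. So for $\|\mu\|_{H^{1/2}_K}\leq1$,
\[
\Bigl|\int Qh\,dx\Bigr|\lesssim\bigl(\|\mu\|_{H^{1/2}_K}+\|v\|\bigr)\|\mu\|_{H^{1/2}_K}[h],
\]
with a similar bound for differences. The contraction mapping theorem now gives $\mu$. Since $\mu^{[\geq2]}=-\pi_k(\p_x)^{-1}Q$, the two choices in $[h]$ give
\[
\|\mu^{[\geq2]}\|_{H^1_K}\lesssim K^{-\frac12}\|v\|^2,\qquad\|\mu^{[\geq2]}\|_{L^1}\lesssim K^{-2}\|v\|^2 .
\]

It remains to treat the linear term,
\begin{equation}\label{mu1}
\widehat{\mu^{[1]}}=-\frac{(2k+i\xi)\hat q+\hat r}{\pi_k(i\xi)} .
\end{equation}
Clearly $\|\mu^{[1]}\|_{L^2}\lesssim\|v\|_{H^{-1}_K}$. Subtracting the values of the symbols at $\xi=0$ from the low frequency part gives \eqref{split} and the bound for $\mathfrak a$. For $|\xi|\geq2$, the Fourier transform of $\p_x(\mu^{[1]}+\mathfrak c)$ is
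\[
\frac{ik\xi+3k^2-1}{\pi_k(i\xi)}\,\hat q+\frac{3ik\xi+3k^2-1}{i\xi\,\pi_k(i\xi)}\,\hat r=O\Bigl(\frac{K|\hat v|}{K+|\xi|}\Bigr).
\]
The frequencies $|\xi|\leq2$ contribute $O(\|v\|)$ to $\|\mu^{[1]}+\mathfrak c\|_{H^1}$.
\end{proof}

For $v\in X$ and $\vk\in\Gamma^*$ we take $k=\gamma+\vk$, so that $K\simeq|\vk|$, and define
\[
\Phi:=\p_x^{-1}\mu,\qquad\psi:=e^\Phi,\qquad\eta:=\frac{\mu+\mathfrak c}{\vk}.
\]
The function $\mathfrak c$ does not depend on $\vk$. We add it because $\mu$ itself need not be bounded.

Let $\cL:=L^2(\Gamma,|d\vk|)$, and let $\cA$ be the Hilbert space of holomorphic functions that are square integrable on $\Gamma^*$ with respect to area. By the mean value inequality, the $\cL\cap L^\infty(\Gamma)$ norm of a holomorphic function is controlled by its norm in $L^2(\Gamma^*)$, and also by its norm in $L^1(\Gamma^*)$. Integrating Lemma~\ref{l:Ric} over $\Gamma^*$ and using \eqref{Kint}, we obtain
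\begin{equation}\label{Jost}
\|\Phi\|_{L^\infty_x\cA}\lesssim\|v\|_X,\qquad\|\Phi_x\|_{L^2_x\cA}+\|\eta\|_{H^1_x\cA}\lesssim\|v\|,\qquad\|\Phi_x^{[\geq2]}\|_{L^1_x\cL}\lesssim\|v\|^2 .
\end{equation}
Also $\Phi(x)\to0$ in $\cA$ as $x\to-\infty$. All of these objects are holomorphic in $v$.

We have constructed $\psi$ only near $\Gamma$. The next lemma shows that the equations it satisfies extend to all of $\Omega$. Let $\cP$ be the algebra of polynomially bounded holomorphic functions of $\zeta$ in the half-plane $\Re\zeta<\frac12$, and introduce the commuting operators
\[
D:=\p_x+\vk,\qquad D_t:=\p_t+2\gamma\vk .
\]

\begin{lem}\label{l:module}
Let $v\in X^\infty$ with $\|v\|$ small. There are $p_0,p_1$, which belong to $\cP$ together with their derivatives in $x$, such that
\begin{equation}\label{second}
D^2\psi=p_0\psi+p_1D\psi\quad\text{on }\Gamma .
\end{equation}
If $v$ evolves by \eqref{gB} with $\ep=1$, then
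\begin{equation}\label{time}
\Phi_t=\mu_x+2k\mu+\mu^2+\tfrac43q,\qquad D_t\psi=\bigl(p_0-\zeta+\tfrac43q\bigr)\psi+(p_1+2\gamma)D\psi .
\end{equation}
\end{lem}

\begin{proof}
Let $\mu^*$ be the solution given by Lemma~\ref{l:Ric} for the pair $(q,-r)$ at the point $2\gamma$. It is holomorphic in $\Re\zeta\leq\frac12$ and bounded there in every $H^n$. With $y:=2\gamma+\mu^*$, equation \eqref{Ric} is equivalent to
\[
L-\lambda=(\p_x+y)\bigl(\p_x^2-y\p_x+y_x+y^2+2q-1\bigr).
\]
Apply the second factor to $e^{kx}\psi$. The result is $O(|e^{kx}|)$, and it is a multiple of $\exp(-\int_0^xy)$. Since $\Re(k+2\gamma)>0$, letting $x\to-\infty$ shows that it vanishes. This is \eqref{second} with
\[
p_1=\mu^*,\qquad p_0=\zeta-2q-\mu^*_x-3\gamma\mu^*-(\mu^*)^2 .
\]

For $\vk\in\Gamma$, Lemma~\ref{l:Ric} gives a solution of $(L-\lambda)\varphi=0$ of modulus $\simeq|e^{k'x}|$ for each of the three roots $k'$. These roots have distinct real parts. So every solution that is $O(|e^{kx}|)$ on $\R$ is a multiple of $e^{kx}\psi$. By \eqref{Lax}, $(\p_t-P)(e^{kx}\psi)$ is such a solution. Letting $x\to-\infty$ shows that the multiple is $-k^2$. Both identities in \eqref{time} follow, using $k^2=\zeta+\gamma^2+2\gamma\vk$.
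\end{proof}

\begin{cor}\label{c:flow}
Take $\ep=1$. For data in $X$ with $\|v(0)\|$ small, the solution of \eqref{gB} stays in $X$, and it is jointly continuous in $(t,v(0))$ in the topology of $X$.
\end{cor}

\begin{proof}
For smooth solutions, \eqref{split} and \eqref{time} give
\[
\Bigl[\frac{\p_x^{-1}(2kq_{\leq1}+r_{\leq1})}{3k^2-1}\Bigr]_0^t=P_{\leq2}\Bigl\{\bigl[\mathfrak a+\p_x^{-1}\mu^{[\geq2]}\bigr]_0^t-\int_0^t\bigl(\mu_x+2k\mu+\mu^2+\tfrac43q\bigr)\,dt'\Bigr\}.
\]
The right side is a continuous function of $(t,v(0))\in\R\times H^{-\frac12}$, with values in the bounded continuous functions that vanish at $-\infty$. Use two values of $k$ and the density of $X^\infty$.
\end{proof}\section{The decoupling map}\label{s:map}

We begin with the Hardy spaces in which the factorization takes place; see \cite{Garnett} for background. Every function on $\Gamma$ can be written uniquely as $h=A(\zeta)+\vk B(\zeta)$. We put $h^{\mathrm{odd}}:=\vk B$ and note that
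\[
\|h\|_\cL^2\simeq\int_{\Re\zeta=\frac12}\bigl(|\zeta|^{-\frac12}|A|^2+|\zeta|^{\frac12}|B|^2\bigr)|d\zeta| .
\]
Let $\mathcal H^2_\pm$ be the Hardy spaces of the half-planes $\pm(\Re\zeta-\frac12)>0$, and set
\begin{align*}
\Lin&:=(1-\zeta)^{\frac14}\mathcal H^2_-+\vk(1-\zeta)^{-\frac14}\mathcal H^2_-,\\
\Lout&:=\zeta^{\frac14}\mathcal H^2_++\vk\zeta^{-\frac14}\mathcal H^2_+ .
\end{align*}
Their elements extend holomorphically to $\Omega$ and to $\C\setminus\overline\Omega$, respectively. The weights $|\zeta|^{\pm\frac12}$ are in the Muckenhoupt class $A_2$, so $\cL=\Lin\oplus\Lout$. The bounded projection $\Pi$ onto $\Lout$ is the Cauchy integral over $\Gamma$. Deforming the contour locally shows that $\Pi\Phi$ and $(1-\Pi)\Phi$ are bounded functions when $\Phi\in\cA$.

The space $\Lout$ contains $\vk^{-1}$, and it is stable under multiplication by bounded holomorphic functions on $\C\setminus\overline\Omega$. Cauchy's formula and the Fej\'er--Riesz inequality give
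\begin{equation}\label{FR}
\sup_{\vk\geq1}|h(\vk)|^2+\int_1^\infty|h(\vk)|^2\,d\vk\lesssim\|h\|_\cL^2\qquad\text{for }h\in\Lout .
\end{equation}
Finally, let $\cN:=\bigcup_n(1-\zeta)^n\mathcal H^2_-$. This is a $\cP$-module containing $\cP$. By Smirnov's theorem, $(\cN+\vk\cN)\cap\cL=\Lin$.

\begin{lem}\label{l:WH}
For $(\Phi,\eta)$ in a small ball of $\cA\times\cA$, define
\[
Th:=e^\Phi\bigl(h+\eta h^{\mathrm{odd}}\bigr),\qquad\cM:=T(\cN+\vk\cN).
\]
There is a unique $f=f[\Phi,\eta]\in\cM\cap(1+\Lout)$. The map $(\Phi,\eta)\mapsto f-1\in\Lout$ is bounded and holomorphic, with $f[0,\eta]=1$ and $f[\Phi,0]=e^{\Pi\Phi}$. Moreover,
\begin{equation}\label{Liouville}
\cM\cap\vk\Lout=\C f\qquad\text{and}\qquad\cM\cap\Lout=\{0\}.
\end{equation}
\end{lem}

\begin{proof}
If $\delta$ is the radius of the ball, then on $\Gamma$ we have
\begin{equation}\label{Tsmall}
|Th-h|(\vk)\lesssim\delta\bigl(|h(\vk)|+|h(-\vk)|\bigr).
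\end{equation}
So $(1-\Pi)T$ is invertible on $\Lin$. Let $h\in\Lin$ solve $(1-\Pi)Th=-(1-\Pi)(e^\Phi-1)$. Then $f:=T(1+h)$ belongs to $\cM\cap(1+\Lout)$ and depends holomorphically on $(\Phi,\eta)$.

Suppose $E=Th_1\in\vk\Lout$, where $h_1=A_1+\vk B_1$ with $A_1,B_1\in\cN$ and $A_1(0)=0$. By \eqref{Tsmall} we have $h_1/\vk\in\cL$, and so $h_1/\vk=B_1+\vk A_1/\zeta\in\Lin$. Using \eqref{Tsmall} again,
\[
\|h_1/\vk\|_\cL=\bigl\|(1-\Pi)\bigl((h_1-E)/\vk\bigr)\bigr\|_\cL\lesssim\delta\|h_1/\vk\|_\cL .
\]
Hence $h_1=0$. It follows that $\cM\cap\vk\Lout$ has dimension at most one. It contains $f$, which does not belong to $\cL$. Since $\Lout\subseteq\vk\Lout$, this proves \eqref{Liouville} and the uniqueness of $f$. The two special values correspond to $h=0$ and to $1+h=e^{-(1-\Pi)\Phi}$.
\end{proof}

From now on $v$ is small in $X$, and $f(x):=f[\Phi(x),\eta(x)]$ with $\Phi,\eta$ as in Section~\ref{s:Jost}. Since $T(A+\vk B)=(A+\mathfrak cB)\psi+BD\psi$, the corresponding space for $v\in X^\infty$ is
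\[
\cM=\cN\psi+\cN D\psi .
\]
The function $h$ in the proof above is smooth in $(t,x)$ with values in $\Lin$. So Lemma~\ref{l:module} shows that at each point
\begin{equation}\label{closed}
Df,\ D^2f,\ D_tf\in\cM ,
\end{equation}
where the last inclusion refers to solutions of \eqref{gB}.

\begin{prop}\label{p:V}
There is a holomorphic map $v\mapsto V\in X$ on a small ball of $X\times X$ such that
\begin{equation}\label{Sch}
f_{xx}+2\vk f_x=Vf\qquad\text{for }v\in X^\infty .
\end{equation}
It commutes with translations, maps real pairs to real functions, and satisfies
\begin{equation}\label{Vbounds}
V^{[1]}=-\frac{4\Lambda}{3\Lambda+\p_x}\,v^-,\qquad\|V^{[\geq2]}\|\lesssim\|v\|_X\|v\| .
\end{equation}
Moreover,
\begin{equation}\label{ab}
V^{[\geq2]}=a_x+b,\qquad\text{with}\quad\|a\|_{L^2}\lesssim\|v\|_X\|v\|\quad\text{and}\quad\|b\|_{L^1}\lesssim\|v\|^2 .
\end{equation}
\end{prop}

\begin{proof}
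Let $v\in X^\infty$. By \eqref{closed}, $f_{xx}+2\vk f_x=(D^2-\zeta)f$ belongs to $\cM\cap\vk\Lout$. So \eqref{Liouville} gives \eqref{Sch} with a function $V(x)$ that does not depend on $\vk$. For real $v$, uniqueness gives $f(\bar\vk)=\overline{f(\vk)}$, so $V$ is real.

From \eqref{Jost} and the chain rule,
\[
\|f-1\|_{L^\infty_x\cL}\lesssim\|v\|_X,\qquad\|f_x\|_{L^2_x\cL}\lesssim\|v\|,
\]
and $f\to1$ as $x\to-\infty$. By \eqref{FR}, $f$ is uniformly close to $1$ for $\vk\geq1$, and $m:=f_x/f$ satisfies
\begin{equation}\label{mbound}
\sup_{\vk\geq1}\|m\|_{L^2}^2+\int_1^\infty\|m\|_{L^2}^2\,d\vk\lesssim\|v\|^2 .
\end{equation}
Equation \eqref{Sch} becomes
\begin{equation}\label{Miura}
V=m_x+2\vk m+m^2=\p_x(m+2\vk\log f)+m^2 .
\end{equation}
The first form gives $\|V\|_{H^{-1}_\vk}\lesssim\|m\|_{L^2}$, and so $\|V\|\lesssim\|v\|$ by \eqref{Kint}. The second form, with $\vk=1$, gives $V\in X$ and $\|V\|_X\lesssim\|v\|_X$. The map $v\mapsto V$ is thus bounded, and it is holomorphic along complex lines. By Cauchy's estimates it extends holomorphically from $X^\infty$ to a ball in $X$. Cauchy's estimates on the disk $\{zv:|z|\lesssim\|v\|_X^{-1}\}$ also give
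\begin{equation}\label{Cauchy}
\|V^{[\geq2]}\|+\|m^{[\geq2]}\|_{L^2}\lesssim\|v\|_X\|v\| .
\end{equation}

Now fix $\vk=1$. The holomorphic function $\varrho:=\log f[\Phi,\eta]-\Pi\Phi$ vanishes when $\Phi=0$ and when $\eta=0$. Hence $|\varrho|\lesssim\|\Phi\|_\cA\|\eta\|_\cA$, and $\|\varrho\|_{L^2_x}\lesssim\|v\|_X\|v\|$. By \eqref{Miura}, we have $V^{[\geq2]}=a_x+b$ with
\[
a=m^{[\geq2]}+2\varrho,\qquad b=m^2+2\Pi\Phi_x^{[\geq2]} .
\]
The bounds \eqref{ab} follow from \eqref{Jost}, \eqref{FR}, \eqref{mbound}, and \eqref{Cauchy}. The maps $a$ and $b$ extend from $X^\infty$ just as $V$ does.

Finally, $m^{[1]}=\Pi\mu^{[1]}$. We have $\pi_k(i\xi)=(i\xi+2\vk)(i\xi+\vk+3\gamma)$. So by \eqref{gaps}, the function \eqref{mu1} is $O(|\vk|^{-1})$ at infinity in $\overline\Omega$, and its only pole there is at $\vk=-i\xi/2$. At this point $2\gamma=\Lambda(\xi)$. The projection $\Pi$ selects the polar part, which is
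\[
\widehat{m^{[1]}}=-\frac1{i\xi+2\vk}\cdot\frac{2(\Lambda\hat q+\hat r)}{3\Lambda+i\xi}.
\]
Since $\Lambda q+r=2\Lambda v^-$, this gives the formula for $V^{[1]}$.
\end{proof}

Before computing the evolution of $V$, we recall some facts about Schr\"odinger operators; see \cite{KV,KVZ,Simon}. Let $R_0:=(-\p_x^2+\vk^2)^{-1}$. For real $V\in H^{-1}$, the determinant
\[
\cD(\vk;V):=\det\nolimits_2\bigl(1+\sqrt{R_0}\,V\sqrt{R_0}\bigr)
\]
is holomorphic in $\Re\vk>0$. It vanishes exactly when $-\vk^2$ is an eigenvalue of $-\p_x^2+V$.

Suppose $V$ is small in $H^{-1}$. For $\Re\zeta\geq\frac14$, the equation $m=(2\vk+\p_x)^{-1}(V-m^2)$ has a unique small solution $m(\vk)\in L^2$. For $\Re\vk>0$ it satisfies
\begin{equation}\label{Dm}
g=\frac1{2\vk+m(\vk)-m(-\vk)},\qquad-2\vk\log\cD(\vk;V)=\int m(\vk)^2\,dx .
\end{equation}
The second identity is the Jost--Pais formula $\log\det(1+R_0V)=\int m$ with its linear term removed. Iterating the equation for $m$ shows that if $V\in H^\infty$, then
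\begin{equation}\label{rho}
\rho:=2\vk g=1-\frac V{2\zeta}+O(|\zeta|^{-2}),
\end{equation}
with the error measured in any $H^n$. Lastly, for $\vk\geq1$ the Hilbert--Schmidt norm of $\sqrt{R_0}V\sqrt{R_0}$ is $O(\vk^{-\frac12}\|V\|_{H^{-1}_\vk})$. The resolvent series therefore gives $\|g^{[\geq2]}\|_{L^1}\lesssim\vk^{-3}\|V\|_{H^{-1}_\vk}^2$. By \eqref{Kint}, $F_1$ is analytic from a ball of $H^{-\frac12}$ to $L^1$. As it commutes with translations, it maps $H^\infty$ continuously to $H^\infty$.

\begin{prop}\label{p:flow}
Take $\ep=1$, and let $v$ be a solution of \eqref{gB} with values in $X^\infty$ that stays small in $X$. Then $-\frac34V$ solves \eqref{full} with the lower sign, and $\cD(\vk;V(t))$ is independent of $t$ for all $\Re\vk>0$.
\end{prop}

\begin{proof}
Let $\Re\zeta>\frac12$. The functions $f(x,\pm\vk)$ are bounded in $x$ and tend to $1$ at $-\infty$. So $e^{\pm\vk x}f(x,\pm\vk)$ are the Weyl solutions for $V$, with the same Wronskian as $e^{\pm\vk x}$. Hence $\rho=f(\vk)f(-\vk)$ and
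\begin{equation}\label{kappaf}
\vk f=\rho Df-\tfrac12\rho_xf .
\end{equation}
This identity passes to boundary values on $\Gamma$.

Let $\sigma:=2\gamma(\rho-1+\frac V{2\zeta})$, which is $O(|\zeta|^{-\frac32})$ by \eqref{rho}. For $\Re\zeta\geq\frac12$ define
\[
\beta(\zeta):=\frac V{\sqrt3\,\zeta}-\frac1{2\pi i}\int_{\frac13-i\infty}^{\frac13+i\infty}\frac{\sigma(\zeta')}{\zeta-\zeta'}\,d\zeta' .
\]
Then $\beta$ is holomorphic and is $O(|\zeta|^{-1})$ in every $H^n$. It follows that
\[
E:=f_t-\beta Df+\tfrac12\beta_xf\in\Lout .
\]
On the other hand, \eqref{kappaf} gives $E=D_tf-\tilde\beta Df+\frac12\tilde\beta_xf$, where $\tilde\beta:=\beta+2\gamma\rho$. Moving the contour across $\zeta$, we find on $\Re\zeta=\frac12$ that
\[
\tilde\beta=2\gamma+\frac{\gamma(0)-\gamma(\zeta)}\zeta V-\frac1{2\pi i}\int_{\frac23-i\infty}^{\frac23+i\infty}\frac{\sigma(\zeta')}{\zeta-\zeta'}\,d\zeta' .
\]
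Thus $\tilde\beta,\tilde\beta_x\in\cP$, and $E\in\cM$ by \eqref{closed}. By \eqref{Liouville}, $E=0$.

The compatibility of $E=0$ with \eqref{Sch} gives
\[
V_t=2(V+\zeta)\beta_x+V_x\beta-\tfrac12\beta_{xxx}.
\]
Letting $\zeta\to+\infty$, we obtain $V_t=\frac2{\sqrt3}V_x-\frac1{\pi i}\p_x\int\sigma\,d\zeta'$. We collapse the contour onto the cut $[1,\infty)$, where $\gamma(\zeta\pm i0)=\mp i\sqrt{(\zeta-1)/3}$, to get
\[
V_t=\frac2{\sqrt3}V_x+\frac4{\sqrt3\pi}\p_x\int_1^\infty\sqrt{\zeta-1}\Bigl(\rho-1+\frac V{2\zeta}\Bigr)d\zeta .
\]
Now $\rho^{[1]}=-2(4\zeta-\p_x^2)^{-1}V$ and
\[
\int_1^\infty\sqrt{\zeta-1}\Bigl(\frac1\zeta-\frac1{\zeta+\xi^2/4}\Bigr)d\zeta=\pi\Bigl(\sqrt{1+\xi^2/4}-1\Bigr).
\]
So the linear terms add up to $\Lambda V_x$, and
\[
V_t=\p_x\Bigl[\Lambda V+\frac{16}{\sqrt3\pi}\int_1^\infty\vk^2\sqrt{\vk^2-1}\,g^{[\geq2]}(\vk,V)\,d\vk\Bigr].
\]
This is the stated equation for $-\frac34V$.

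For $\vk\geq1$, \eqref{Miura} gives $\p_t\p_x^{-1}(m^2)=\p_x^{-1}V_t-m_t-2\vk f_t/f$. Since $f_t/f=\beta(\vk+m)-\frac12\beta_x$, every term on the right belongs to $H^\infty$. Letting $x\to+\infty$ shows that $\int m^2$ is conserved. By \eqref{Dm} and analytic continuation, so is $\cD$.
\end{proof}

Exchanging $v^+$ with $v^-$ reverses time in \eqref{gB}. We therefore define $\cW=(\cW^+,\cW^-)$ by
\[
\cW^-(v)(x):=-\tfrac34V\bigl(x+\tfrac1{2\sqrt3}\bigr),\qquad\cW^+(v^+,v^-):=\cW^-(v^-,v^+).
\]
By \eqref{Vbounds}, $d\cW(0)=M_1$, which is an automorphism of $X$. So $\cW$ is an analytic diffeomorphism on a small ball $\cB$, and there
\begin{equation}\label{equiv}
\|\cW(v)\|_X\simeq\|v\|_X,\qquad\|\cW(v)\|\simeq\|v\| .
\end{equation}

Higher regularity follows from analyticity and translation invariance alone. For $0<\theta\leq1$, set $\|v\|_{X_\theta}:=\|v\|_X+\theta^{-\frac12}\|v\|$.

\begin{lem}\label{l:tame}
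Suppose that $s>0$ and $0<\theta\leq1$, or that $s\geq-\frac12$ and $\theta=1$. If $\|v\|_{X_\theta}$ is less than a small absolute constant, then
\[
\|\cW^{[\geq2]}(v)\|_{H^s_\theta}+\|\cW^{[\geq2]}(v)\|_{H^{s-1}_\theta}\lesssim_s\|v\|_{X_\theta}\|v\|_{H^s_\theta}.
\]
For $\theta=1$, the same holds for $\cW^{-1}$.
\end{lem}

\begin{proof}
Let $\|h\|_Z:=\|h\|+\|h\|_{H^{-1}_\theta}$. By \eqref{Vbounds} and \eqref{ab}, we have $\|\cW^{[\geq2]}(v)\|_Z\lesssim\|v\|_{X_\theta}\|v\|$ for complex $v$. This settles the case $s=-\frac12$. For $\ell\geq2$, Cauchy's estimates give
\begin{equation}\label{Taylor}
\|\cW^{[\ell]}(v)\|_Z\leq C^\ell\|v\|_{X_\theta}^{\ell-1}\|v\| .
\end{equation}
By polarization, the corresponding $\ell$-linear map from $X_\theta$ to $Z$ has norm at most $C^\ell\theta^{\frac12}$.

If $\hat h$ is supported in $[-K,K]$, then $y\mapsto h(\cdot+y)$ is an entire function of exponential type $K$ with values in $X$. By translation invariance and the Paley--Wiener theorem, $\cW^{[\ell]}(h)$ has frequencies in $[-\ell K,\ell K]$. So $P_{>N}\cW^{[\ell]}(v_{\leq N/2\ell})=0$. If $N\geq2\ell\theta$, then $\theta^{\frac12}\|v_{>N/2\ell}\|_{X_\theta}\lesssim\|v_{>N/2\ell}\|$ by the Cauchy--Schwarz inequality. For such $N$ we conclude that
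\[
\|P_{>N}\cW^{[\ell]}(v)\|_Z\leq C^\ell\|v\|_{X_\theta}^{\ell-1}\|v_{>N/2\ell}\| .
\]
Multiply by the geometrically increasing weight $N^s\langle N\rangle^{\frac12}$ and square-sum over dyadic $N$, using \eqref{Taylor} for the frequencies $\lesssim\ell\theta$. This gives
\[
\|\cW^{[\ell]}(v)\|_{H^s_\theta}+\|\cW^{[\ell]}(v)\|_{H^{s-1}_\theta}\lesssim_s\ell^{s+\frac12}C^\ell\|v\|_{X_\theta}^{\ell-1}\|v\|_{H^s_\theta},
\]
which we sum in $\ell$. When $\theta=1$ we have $Z=H^{-\frac12}$, and \eqref{Taylor} for $\cW^{-1}$ follows from \eqref{equiv}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:exact}(i) and (ii)]
After shrinking $\cB$, part (i) follows from the construction and Lemma~\ref{l:tame}.

Proposition~\ref{p:flow} shows that $\cW$ maps smooth solutions to smooth solutions. For other solutions, approximate the data in $X$, and use Corollary~\ref{c:flow} and the continuity of $F_1$. Proposition~\ref{p:flow} also shows that $d\cW$ carries the vector field of \eqref{gB} to that of \eqref{full} at every point of $\cB\cap X^\infty$. An $H^\infty$ solution $w$ of \eqref{full} with values in $\cW(\cB)$ is $C^1$ in time with values in $X$. By the chain rule, $\cW^{-1}(w)$ is then a smooth solution of \eqref{gB}.
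\end{proof}

\section{A priori estimates}\label{s:AP}

To use $\cW$ for all time we must keep the solution in $\cB$. We do this on the KdV side, where the conservation laws do not depend on $\ep$. Throughout this section, $J$ is an interval containing zero, $V\in C(J;H^\infty)$ is real, and $\cD(\cdot\,;V(t))$ is independent of $t$.

The first lemma is a variant of the estimates of Koch--Tataru \cite{KT} and Killip--Vi\c san--Zhang \cite{KVZ}. We include a proof because we need equicontinuity for every $s$. Fix an integer $p\geq2$. A \emph{weight} is a function $\omega$ of dyadic $N\geq1$ with
\[
\omega(1)=1,\qquad2\leq\omega(2N)/\omega(N)\leq2^{2p-1}.
\]
With $V_1:=V_{\leq1}$ and $V_N:=V_{\leq N}-V_{\leq N/2}$ for $N\geq2$, we set $\|V\|_\omega^2:=\sum_N\omega(N)\|V_N\|_{H^{-1}}^2$.

\begin{lem}\label{l:Sobolev}
If $\|V(0)\|\leq R$, then $\|V(t)\|_\omega\lesssim_{p,R}\|V(0)\|_\omega$ for all $t\in J$ and all weights $\omega$.
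\end{lem}

\begin{proof}
After the KdV rescaling, by a factor depending on $p$ and $R$, we may assume that $\|V(0)\|_{H^{-1}}\leq\delta$ with $\delta=\delta(p)$ small. Let $I(\vk):=\int m(\vk)^2\,dx$ for $\vk\geq1$. Iterating $m=(2\vk+\p_x)^{-1}(V-m^2)$ shows that
\[
I^{[2]}(\vk)=\int\frac{|\hat V|^2}{\xi^2+4\vk^2}\,d\xi ,
\]
and that the $\ell$-linear form of $I^{[\ell]}(\vk)$ has norm at most $C^\ell$ on $H^{-1}$. By \eqref{Dm}, $I(\vk)$ is conserved while $V$ is small. A continuity argument with $\vk=1$ gives $\|V(t)\|_{H^{-1}}\lesssim\|V(0)\|_{H^{-1}}$ on $J$.

Define constants $c_j$, independent of $N$, by
\[
\sum_{j=1}^p\frac{c_j}{\xi^2+4j^2N^2}=\frac{\xi^{2p-2}}{\prod_{j=1}^p(\xi^2+4j^2N^2)} .
\]
Then $\sum_jc_jj^{-2n}=0$ for $1\leq n<p$. The quantities $E_N:=\sum_jc_jI(jN)$ are conserved, and
\begin{equation}\label{E2}
\|V\|_{H^{-1}}^2+\sum_N\omega(N)E_N^{[2]}\simeq_p\|V\|_\omega^2 .
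\end{equation}

Suppose that all arguments of $I^{[\ell]}$ have frequencies at most $2K$, where $K\geq1$. The same iteration shows that $I^{[\ell]}$ extends holomorphically to $|\vk|\geq2\ell K$, has norm at most $C^\ell$ there, and vanishes at infinity. Replacing $\vk$ by $-\vk$ has the same effect as reflecting $V$, which does not change $\cD$. So the extension is even in $\vk$. Expanding it in $\vk^{-2}$, we see that on such arguments $E_N^{[\ell]}$ has norm $\lesssim_pC^\ell\min\{1,\ell K/N\}^{2p}$.

Now write $E_N^{[\ell]}(V)$ as a telescoping sum of the differences $E_N^{[\ell]}(V_{\leq K})-E_N^{[\ell]}(V_{\leq K/2})$, starting from $E_N^{[\ell]}(V_1)$. Each difference contains a factor $V_K$. By translation invariance, it contains a second factor with frequencies at least $K/8\ell$. Summing first in $N$, we get for $\ell\geq3$ that
\begin{align*}
\sum_N\omega(N)|E_N^{[\ell]}|&\lesssim_p\ell^{2p}C^\ell\delta^{\ell-2}\Bigl(\|V\|_{H^{-1}}^2+\sum_{K\geq2}\omega(K)\|V_K\|_{H^{-1}}\|V_{>K/8\ell}\|_{H^{-1}}\Bigr)\\
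&\lesssim_p\ell^{3p}C^\ell\delta^{\ell-2}\|V\|_\omega^2 .
\end{align*}
The sum over $\ell\geq3$ is $O_p(\delta\|V\|_\omega^2)$, so the lemma follows from \eqref{E2}.
\end{proof}

Given $s\geq-\frac12$, take $p\geq s+2$. The weight $N^{2s+2}$ gives the $H^s$ norm. A precompact subset of $H^s$ is bounded in $\|\cdot\|_\omega$ for some weight with $\omega(N)N^{-2s-2}\to\infty$. So orbits that start in such a set are bounded and equicontinuous in $H^s$.

It remains to bound the primitive of $V$, which is not controlled by any Sobolev norm. Let $S(V):=\sum_j|E_j|^{\frac12}$, where $E_j$ are the negative eigenvalues of $-\p_x^2+V$. We use the two inequalities
\begin{equation}\label{LT}
-\tfrac14\int U\,dx\leq S(U)\quad\text{for }U\in C_c^\infty,\qquad S(U)\leq\tfrac12\int|U|\,dx\quad\text{for }U\in L^1 .
\end{equation}
The first follows from the Zakharov--Faddeev trace formula \cite{ZF}. The second is the endpoint Lieb--Thirring inequality \cite{Weidl,HLT}. Eigenvalue sums were used to control potentials in a related way in \cite{DR}.

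\begin{lem}\label{l:primitive}
Suppose also that $\|V(0)\|_{H^{-1/2}\cap Y}\leq R$, and that $V(t)-V(0)\in\p_xH^\infty$ for all $t\in J$. Then $\|V(t)\|_X\lesssim_R1$ on $J$.
\end{lem}

\begin{proof}
Write $V(0)=a_x+b$ with $\|a\|_{L^2}+\|b\|_{L^1}\leq2R$. As quadratic forms,
\[
-\p_x^2+V(0)\geq\tfrac12\bigl(-\p_x^2-4a^2-2|b|\bigr).
\]
The determinant fixes the eigenvalues, so \eqref{LT} gives $S(V(t))=S(V(0))\lesssim_R1$. The function $\Theta:=\p_x^{-1}V(t)$ has limits $0$ at $-\infty$ and $\int b$ at $+\infty$.

Fix a smooth $\vartheta_0$ equal to $0$ for $x\leq0$ and to $\frac\pi2$ for $x\geq1$. For $x_2\geq x_1+1$, let $\vartheta(x):=\vartheta_0(x-x_1)+\vartheta_0(x-x_2)$ and
\[
U:=V(t)\sin^2\vartheta+\vartheta_x^2\in C_c^\infty .
\]
The IMS localization formula for the partition $\sin^2\vartheta+\cos^2\vartheta=1$ gives
\[
-\p_x^2+U\geq\sin\vartheta\,\bigl(-\p_x^2+V(t)\bigr)\sin\vartheta .
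\]
By the min-max principle, $S(U)\leq S(V(t))$. Set $\varphi(x):=(\sin^2\vartheta_0)'(-x)$, which has integral one. The first inequality in \eqref{LT} now gives
\[
(\varphi*\Theta)(x_2)-(\varphi*\Theta)(x_1)=\int V(t)\sin^2\vartheta\,dx\geq-C_R .
\]
Letting $x_1\to-\infty$ bounds $\varphi*\Theta$ from below, and letting $x_2\to+\infty$ bounds it from above. Finally, $\|P_{\leq1}\Theta-\varphi*\Theta\|_{L^\infty}\lesssim\|V(t)\|\lesssim_R1$ by Lemma~\ref{l:Sobolev}.
\end{proof}

\section{The long wave limit}\label{s:LW}

Let $\cS_\ep h(x):=\ep^2h(\ep x)$ and $\cW_\ep:=\cS_\ep^{-1}\cW\cS_\ep$. Then $d\cW_\ep(0)=M_\ep$. Since $g(x;\ep\vk,\cS_\ep V)=\ep^{-1}g(\ep x;\vk,V)$, the map $\cW_\ep$ takes solutions of \eqref{gB} to solutions of \eqref{full}. For $s\geq-\frac12$ and $\ep\leq\frac12$ we have
\begin{equation}\label{scaling}
\begin{gathered}
\|\cS_\ep h\|_{H^s_\ep}=\ep^{\frac32+s}\|h\|_{H^s},\qquad\|\cS_\ep h\|\leq\ep^{\frac32+\min\{s,0\}}\|h\|_{H^s},\\
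\|\cS_\ep h\|_X\lesssim_s\nu\|h\|_{H^s\cap X}.
\end{gathered}
\end{equation}
For the last bound, note that $\|\p_x^{-1}P_{\leq1}\cS_\ep h\|_{L^\infty}=\ep\|\p_x^{-1}P_{\leq1/\ep}h\|_{L^\infty}$, and apply the Cauchy--Schwarz inequality on $1\leq|\xi|\leq2/\ep$. The first identity holds for every real $s$.

The next lemma says that $\cW_\ep$ is close to its linear part on bounded sets.

\begin{lem}\label{l:near}
Let $s\geq-\frac12$ and $B>0$, and let $\ep$ be small depending on $s$ and $B$. Then the ball of radius $B$ in $H^s\cap X$ lies in both the domain and the range of $\cW_\ep$. If $w^\ep=\cW_\ep(v^\ep)$ and either $v^\ep$ or $w^\ep$ lies in this ball, then
\begin{gather*}
\|\cS_\ep v^\ep\|_X+\|M_\ep v^\ep-w^\ep\|_{H^s}\lesssim\nu,\\
\|v^\ep\|_{H^s}+\|w^\ep\|_{H^s}+\|v^\ep-w^\ep\|_Y\lesssim1 .
\end{gather*}
If $s>0$, then also $\|M_\ep v^\ep-w^\ep\|_{H^{s-1}}\lesssim\ep^2$. The constants depend only on $s$ and $B$.
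\end{lem}

\begin{proof}
The first claim follows from \eqref{scaling}. Let $v:=\cS_\ep v^\ep$ and $G:=\cW^{[\geq2]}(v)$. We have $v\in H^s$ by Theorem~\ref{t:exact}(i). By \eqref{equiv} and \eqref{scaling},
\[
\|v\|_X\lesssim\nu,\qquad\|v\|\lesssim\ep^{\frac32+\min\{s,0\}}\leq\ep .
\]
If $s>0$, then $\|v\|_{X_\ep}\lesssim\ep$, and Lemma~\ref{l:tame} gives
\begin{equation}\label{Gpos}
\|G\|_{H^s_\ep}+\|G\|_{H^{s-1}_\ep}\lesssim\ep\|v\|_{H^s_\ep}.
\end{equation}
If $s\leq0$, we use Lemma~\ref{l:tame} with $\theta=1$ for $|\xi|\geq1$, and we write $G=a_x+b$ as in \eqref{ab} for $|\xi|\leq1$. Since $\int_{-1}^1(\ep^2+\xi^2)^s\,d\xi\lesssim(\nu/\ep)^2$, we obtain
\[
\|G\|_{H^s_\ep}\lesssim\|G\|_{H^s}+\|a\|_{L^2}+\tfrac\nu\ep\|b\|_{L^1}\lesssim\nu\|v\|_{H^s}\leq\nu\|v\|_{H^s_\ep}.
\]
In both cases, $\|M_\ep v^\ep-w^\ep\|_{H^s}\lesssim\nu\|v^\ep\|_{H^s}$. For small $\ep$ this gives $\|v^\ep\|_{H^s}\simeq\|w^\ep\|_{H^s}\lesssim1$. The bound in $H^{s-1}$ follows from \eqref{Gpos} and \eqref{scaling}.

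Finally, $\cW(v)-v=(a+\tilde a)_x+b$, where $\tilde a:=\p_x^{-1}(M_1-1)v$ satisfies $\|\tilde a\|_{L^2}\lesssim\|v\|$. Hence
\[
\|v^\ep-w^\ep\|_Y\lesssim\ep^{-\frac12}\|a+\tilde a\|_{L^2}+\ep^{-1}\|b\|_{L^1}\lesssim\ep^{\frac12}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
In part (i) we set $w^\ep(0):=\cW_\ep(v^\ep(0))$, and in part (ii) we set $v^\ep(0):=\cW_\ep^{-1}(w^\ep(0))$. In both cases Lemma~\ref{l:near} gives $\|w^\ep(0)\|_{H^s\cap Y}\lesssim1$. Also $\|\cS_\ep v^\ep(0)\|\lesssim\ep$, so $v^\ep$ is global. We claim that $\cS_\ep v^\ep(t)\in\cB$ for all $t$, and that $w^\ep(t):=\cW_\ep(v^\ep(t))$ satisfies
\begin{equation}\label{claim}
\sup_{t\in\R}\|w^\ep(t)\|_{H^s\cap X}\leq B,\qquad\sup_{t\in\R}\|w^\ep(t)\|_\omega\lesssim\|w^\ep(0)\|_\omega ,
\end{equation}
for some $B=B(s,R)$ and every weight $\omega$, where $p:=\lceil s+2\rceil$.

Suppose first that $w^\ep(0)\in H^\infty$, so that $v^\ep(0)\in X^\infty$. Let $J$ be the largest open interval containing zero on which $\cS_\ep v^\ep(t)\in\cB$. By Proposition~\ref{p:flow} and scaling, each of the potentials $-\frac43w^{\ep,\pm}$ satisfies the hypotheses of Lemmas~\ref{l:Sobolev} and~\ref{l:primitive} on $J$. So the bounds \eqref{claim} hold on $J$, with constants independent of $\ep$. Lemma~\ref{l:near} then gives
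\begin{equation}\label{inside}
\|\cS_\ep v^\ep(t)\|_X\lesssim\nu\qquad\text{for }t\in J .
\end{equation}
For small $\ep$, the solution therefore stays in $\frac12\cB$, and so $J=\R$.

In general, we apply this to the data $P_{\leq N}w^\ep(0)$. They are bounded in $H^s\cap Y$ and converge to $w^\ep(0)$ in $X$. By Corollary~\ref{c:flow}, the corresponding solutions of \eqref{gB} converge to $v^\ep$ in $X$, locally uniformly in time. Thus \eqref{inside} holds for all $t$, the corresponding solutions of \eqref{full} converge to $w^\ep$ in $X$, and \eqref{claim} follows by lower semicontinuity. The second bound in \eqref{claim} shows that the orbit of $w^\ep$ is equicontinuous in $H^s$. Hence $w^\ep\in C(\R;H^s)$.

By \eqref{claim}, Lemma~\ref{l:near} applies at every time with the same $B$. This gives the uniform bound for $v^\ep$ and the estimate \eqref{rate1}. It also gives \eqref{rate2}, because $\|(M_\ep-1)h\|_{H^{s-2}}\lesssim\ep^2\|h\|_{H^s}$.

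Finally, suppose that the given data converge in $H^s$. By \eqref{rate1} at $t=0$, the functions $w^\ep(0)$ converge in $H^s$. For any sequence $\ep_n\to0$, the set $\{w^{\ep_n}(t):t\in\R,\ n\geq1\}$ is then bounded and equicontinuous in $H^s$, by \eqref{claim}. On such a set $M_\ep^{-1}\to1$ uniformly. Together with \eqref{rate1}, this proves that
\[
\sup_{t\in\R}\|v^{\ep_n}(t)-w^{\ep_n}(t)\|_{H^s}\to0 .
\]
Adding the two components gives \eqref{limit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:exact}(iii)]
Fix $\ep=\ep_0$ as in the proof above, with $s=-\frac12$ and $R=1$. If $v(0)$ is small enough in $H^{-\frac12}\cap Y$, then $\|\cS_\ep^{-1}v(0)\|_{H^{-1/2}\cap Y}\leq1$. The claim established in that proof shows that $v(t)\in\cB$ for all $t\in\R$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} A.~Badanin and E.~Korotyaev. Inverse problem for the $L$-operator in the Lax pair of the Boussinesq equation on the circle. Preprint, 2024. arXiv:2408.01873.

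\bibitem{BCM} D.~Bambusi, A.~Carati, and A.~Maiocchi. A survey on rigorous results for the dynamics of periodic FPU chains. Preprint, 2026. arXiv:2606.07018.

\bibitem{BC} R.~Beals and R.~R. Coifman. Scattering and inverse scattering for first order systems. \emph{Comm. Pure Appl. Math.}, 37:39--90, 1984.

\bibitem{CS} M.~Chen and M.~Shan. Endpoint well-posedness for the Boussinesq equation. Preprint, 2026. arXiv:2610.34793.

\bibitem{DR} D.~Damanik and C.~Remling. Schr\"odinger operators with many bound states. \emph{Duke Math. J.}, 136:51--80, 2007.

\bibitem{GPR} M.~Gallone, A.~Ponno, and B.~Rink. Korteweg--de Vries and Fermi--Pasta--Ulam--Tsingou: asymptotic integrability of quasi unidirectional waves. 2020. arXiv:2010.03520.

\bibitem{Garnett} J.~B. Garnett. \emph{Bounded analytic functions}. Springer, New York, revised first edition, 2007.

\bibitem{Givental} A.~Givental. $A_{n-1}$ singularities and $n$KdV hierarchies. \emph{Mosc. Math. J.}, 3:475--505, 2003.

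\bibitem{HG} B.~Harrop-Griffiths. On the long wave limit of the good Boussinesq equation. Preprint, 2026. arXiv:2610.24831.

\bibitem{HW} A.~Hoffman and C.~E. Wayne. Counter-propagating two-soliton solutions in the Fermi--Pasta--Ulam lattice. \emph{Nonlinearity}, 21:2911--2947, 2008.

\bibitem{HJ} Y.~Hong and J.~Jang. Long-time validity of the Korteweg--de Vries approximation for the Boussinesq equation. Preprint, 2026. arXiv:2609.30786.

\bibitem{HY} Y.~Hong and C.~Yang. On the Korteweg--de Vries limit for the Boussinesq equation. \emph{J. Differential Equations}, 408:94--116, 2024.

\bibitem{HLT} D.~Hundertmark, E.~H. Lieb, and L.~E. Thomas. A sharp bound for an eigenvalue moment of the one-dimensional Schr\"odinger operator. \emph{Adv. Theor. Math. Phys.}, 2:719--731, 1998.

\bibitem{KV} R.~Killip and M.~Vi\c san. KdV is well-posed in $H^{-1}$. \emph{Ann. of Math. (2)}, 190:249--305, 2019.

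\bibitem{KVZ} R.~Killip, M.~Vi\c san, and X.~Zhang. Low regularity conservation laws for integrable PDE. \emph{Geom. Funct. Anal.}, 28:1062--1090, 2018.

\bibitem{Kishimoto} N.~Kishimoto. Sharp local well-posedness for the ``good'' Boussinesq equation. \emph{J. Differential Equations}, 254:2393--2433, 2013.

\bibitem{KT} H.~Koch and D.~Tataru. Conserved energies for the cubic nonlinear Schr\"odinger equation in one dimension. \emph{Duke Math. J.}, 167:3207--3313, 2018.

\bibitem{Kodama} Y.~Kodama. Normal forms for weakly dispersive wave equations. \emph{Phys. Lett. A}, 112:193--196, 1985.

\bibitem{McKean} H.~P. McKean. Boussinesq's equation on the circle. \emph{Comm. Pure Appl. Math.}, 34:599--691, 1981.

\bibitem{Schneider} G.~Schneider. The long wave limit for a Boussinesq equation. \emph{SIAM J. Appl. Math.}, 58:1237--1245, 1998.

\bibitem{SW} G.~Segal and G.~Wilson. Loop groups and equations of KdV type. \emph{Publ. Math. IH\'ES}, 61:5--65, 1985.

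\bibitem{Simon} B.~Simon. \emph{Trace ideals and their applications}. American Mathematical Society, Providence, RI, second edition, 2005.

\bibitem{WW} C.~E. Wayne and J.~D. Wright. Higher order modulation equations for a Boussinesq equation. \emph{SIAM J. Appl. Dyn. Syst.}, 1:271--302, 2002.

\bibitem{Weidl} T.~Weidl. On the Lieb--Thirring constants $L_{\gamma,1}$ for $\gamma\geq1/2$. \emph{Comm. Math. Phys.}, 178:135--146, 1996.

\bibitem{ZF} V.~E. Zakharov and L.~D. Faddeev. Korteweg--de Vries equation: a completely integrable Hamiltonian system. \emph{Funct. Anal. Appl.}, 5:280--287, 1971.

\bibitem{ZS} V.~E. Zakharov and A.~B. Shabat. Integration of nonlinear equations of mathematical physics by the method of inverse scattering. II. \emph{Funct. Anal. Appl.}, 13:166--174, 1979.

\end{thebibliography}
\end{document}
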